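\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{deff}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}

\newcommand{\E}{\mathrm{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{Random-cluster measures with $q<1$ and the arboreal gas are factors of iid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The random-cluster model with cluster weight $q<1$ and its limiting case, the arboreal gas, are shown to be factors of iid. On every locally finite graph and for all values of the parameters, the wired measure is the law of an automorphism-equivariant function of independent Brownian motions placed on the edges. The same holds for any other invariant infinite-volume limit, whatever its boundary conditions. For the free and wired measures with $q\geq 1$, this property was established by H\"aggstr\"om, Jonasson and Lyons through a monotonicity that fails when $q<1$. Our construction needs no monotonicity and no decay of correlations, and thus covers critical and percolating phases. We deduce that these measures are mixing on Cayley graphs, and isomorphic to Bernoulli shifts on $\mathbb{Z}^d$ and on all other amenable Cayley graphs.
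\end{abstract}

\textbf{Keywords}: Random-cluster model, arboreal gas, factor of iid, Bernoulli shift, stochastic localization, innovation process, Lorentzian polynomials.

\section{Introduction}
\label{sect:Introduction}

A random field on a graph is a factor of iid if it can be produced from independent noise by a rule that commutes with the symmetries of the graph. The property implies ergodicity and mixing. On $\mathbb{Z}^d$, and on amenable groups in general, it amounts to being isomorphic to a Bernoulli shift \cite{OW87}; see \cite{Lyons17} for a discussion of the nonamenable case. Determining which models of statistical mechanics have this property is a classical problem.

For the random-cluster model with cluster weight $q\geq1$, the problem was solved in \cite{HJL02}: the free and wired measures are factors of iid for every value of the edge parameter $p$. The authors of \cite{HS22} later determined when the factor can be taken finitary. Both works rest on coupling from the past for a monotone dynamics, which is available because the model satisfies the FKG lattice condition.

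This condition fails for $0<q<1$, and much of the general theory presented in \cite{Grimmett06} is lost with it. The same obstacle is met for the arboreal gas, the model of random forests obtained when $q$ and $p$ tend to zero at proportional rates. On graphs of bounded degree, comparison with Bernoulli percolation handles small edge parameters, but it gives nothing near a phase transition. It also misses the low-temperature arboreal gas on $\mathbb{Z}^d$, $d\geq3$, which has infinite trees and polynomially decaying correlations \cite{BCH24}; see \cite{BCHS21} and \cite{HH24} for more on that model. Recent efforts have concentrated on the correlation between two edges, as in \cite{TZ26} and \cite{NC26}. We do not use such inequalities. To our knowledge, whether these measures are factors of iid for all values of the parameters was open, even on $\mathbb{Z}^d$.

This paper settles the problem. Theorem~\ref{th:Main} states that, for $0<q\leq1$ and for the arboreal gas, every invariant infinite-volume limit on a locally finite graph is a factor of iid, and that the wired measure is always such a limit. Together with \cite{HJL02}, it shows that the wired random-cluster measure is a factor of iid for every $q>0$ and every $p$. We in fact obtain more: the product of the measure with a field of independent Brownian motions is equivariantly isomorphic to a field of independent Brownian motions.

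The noise is the innovation process of a Gaussian observation of the configuration. This is the stochastic localization of \cite{Eldan13}, in the formulation of \cite{EM22}. Its use for building factors of iid is due to \cite{NSZ22}, where the Ising model on regular trees is treated through estimates specific to that model. The difficulty is to prove that the innovations determine the configuration when there are infinitely many coordinates, since information could enter from infinity. We show that a bound on the operator norm of the tilted covariance matrices excludes this, without any assumption on the geometry of the graph. For $q\leq1$, such a bound follows from the log-concavity of the multivariate Tutte polynomial, proved in \cite{BH20}; see also \cite{ALOV24}.

The remaining sections proceed as follows. Section~\ref{sect:Family} defines the measures under study, and Section~\ref{sect:Covariance} bounds their covariance matrices. The representation by Brownian motions is established in Section~\ref{sect:Representation}. In Section~\ref{sect:Wired}, we verify that wired boundary conditions yield an invariant limit on every graph. The main result and its consequences are assembled in Section~\ref{sect:Main}. Standard facts from stochastic calculus are gathered in Appendix~\ref{sect:Appendix}.

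\section{The family of random-cluster measures}
\label{sect:Family}

We begin by fixing notation, and then give a parameterization under which the arboreal gas is a member of the random-cluster family.

\subsection{Graph notations and definitions}

Throughout, $\cG=(\cV,\cE)$ is a countably infinite, locally finite, simple graph, not necessarily connected. A configuration $\omega\in\{0,1\}^{\cE}$ is identified with its set of open edges. An automorphism $\gamma$ of $\cG$ acts on any family $x=(x_e,\,e\in\cE)$ by $(\gamma x)_e=x_{\gamma^{-1}e}$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and the norm of $\ell^2(\cE)$, and $\delta_e$ for its coordinate vectors. Vectors and matrices indexed by a finite subset of $\cE$ are extended by zeros. The symbol $\preceq$ denotes the positive semidefinite order, and $\|\cdot\|_2$ the $L^2$ norm of a random variable.

\begin{deff}[Factor of iid]
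Let $\Gamma$ be a group of automorphisms of $\cG$. A probability measure $\mu$ on $\{0,1\}^{\cE}$ is a $\Gamma$-factor of iid if there exist an iid family $W=(W(e),\,e\in\cE)$, with values in a standard Borel space, and a measurable map $\Phi$ such that $\Phi(W)$ has law $\mu$ and, for every $\gamma\in\Gamma$, $\Phi(\gamma W)=\gamma\Phi(W)$ almost surely.
\end{deff}

\subsection{Finite-volume measures and their limits}

Let $\cH$ be a finite multigraph with $n$ vertices. For a set of edges $\omega$ forming $k(\omega)$ connected components, isolated vertices included, let $c(\omega)=|\omega|-n+k(\omega)$ be its number of independent cycles. For $\beta>0$ and $q\in[0,1]$, define
\begin{equation}
\phi_{\cH,\beta,q}(\omega)=\frac{\beta^{|\omega|}q^{c(\omega)}}{Z_{\cH}},\qquad Z_{\cH}=\sum_{\omega}\beta^{|\omega|}q^{c(\omega)},
\label{eq:FiniteMeasure}
\end{equation}
with the convention $0^0=1$. For $q>0$, the weights in (\ref{eq:FiniteMeasure}) are proportional to $(q\beta)^{|\omega|}q^{k(\omega)}$, so that $\phi_{\cH,\beta,q}$ is the random-cluster measure with cluster weight $q$ and edge parameter $p=q\beta/(1+q\beta)$. For $q=0$, only forests have positive weight, and $\phi_{\cH,\beta,0}$ is the arboreal gas.

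\begin{deff}[Limit measure]
\label{def:Limit}
A probability measure $\mu$ on $\{0,1\}^{\cE}$ is a limit measure if there exist finite sets $\cE_n\uparrow\cE$, finite multigraphs $\cH_n$ with an identification of $\cE_n$ with a subset of their edges, and parameters $\beta_n>0$, $q_n\in[0,1]$, such that, for every finite $\Lambda\subset\cE$, the marginal of $\phi_{\cH_n,\beta_n,q_n}$ on $\Lambda$ converges to that of $\mu$.
\end{deff}

Definition~\ref{def:Limit} covers all subsequential limits under free, wired or periodic boundary conditions, or under any partition of the boundary vertices. Since the parameters may vary with $n$, it also covers limits of random connected spanning subgraphs, which correspond to $q\to0$ with $p$ fixed.

\section{Covariance}
\label{sect:Covariance}

Let $X=(X_e,\,e\in\cE)$ have law $\mu$ and put $\xi_e=X_e-\tfrac12$. For a finite $\Lambda\subset\cE$ and $y\in\mathbb{R}^{\Lambda}$, consider the law of $\xi_\Lambda=(\xi_e,\,e\in\Lambda)$ reweighted proportionally to $\exp\langle y,\xi_\Lambda\rangle$. We denote its mean vector by $a^{\Lambda}(y)$ and its covariance matrix by $C^{\Lambda}(y)$. The map $a^\Lambda$ is smooth with bounded derivatives, and its Jacobian matrix is $C^\Lambda$. The only property of limit measures needed in the next section is the following.

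\begin{theorem}[Covariance bound]
\label{th:Covariance}
Every limit measure satisfies
\begin{equation}
0\preceq C^{\Lambda}(y)\preceq I,\qquad \Lambda\subset\cE\text{ finite},\quad y\in\mathbb{R}^{\Lambda}.
\label{eq:CovBound}
\end{equation}
\end{theorem}

\begin{proof}
We use Theorems~4.10 and~2.30 of \cite{BH20}: for a matroid with $N$ elements and rank function $\mathrm{rk}$, and for $0<q\leq1$, the polynomial
\begin{equation*}
\sum_{\omega}q^{-\mathrm{rk}(\omega)}z_0^{N-|\omega|}\prod_{e\in\omega}z_e
\end{equation*}
is Lorentzian, hence log-concave on the positive orthant. Apply this to the graphic matroid of a finite multigraph $\cH$, for which $\mathrm{rk}(\omega)=|\omega|-c(\omega)$. Setting $z_0=1$ and replacing $z_e$ by $qz_e$, we find that
\begin{equation*}
L(z)=\ln\sum_{\omega}q^{c(\omega)}\prod_{e\in\omega}z_e
\end{equation*}
is concave on the positive orthant. This remains true for $q=0$ by taking a pointwise limit. Under the probability measure proportional to the summands, differentiation gives
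\begin{equation*}
z_ez_{e'}\frac{\partial^2L}{\partial z_e\partial z_{e'}}=\mathrm{Cov}(X_e,X_{e'})-\mathbf{1}_{\{e=e'\}}\E[X_e].
\end{equation*}
The covariance matrix is therefore at most $\mathrm{diag}(\E[X_e])\preceq I$. Choosing $z_e=\beta\mathrm{e}^{y_e}$ on $\Lambda$ and $z_e=\beta$ elsewhere, we obtain (\ref{eq:CovBound}) for $\phi_{\cH,\beta,q}$. For fixed $\Lambda$ and $y$, the matrix $C^\Lambda(y)$ is a continuous function of the marginal on $\Lambda$, so the bound passes to limit measures.
\end{proof}

Note that (\ref{eq:CovBound}) bounds an operator on $\ell^2(\cE)$. It gives no bound on the sums $\sum_{e'}|C^\Lambda_{ee'}(y)|$, which is what an argument of Dobrushin type would require.

\section{Stochastic representation}
\label{sect:Representation}

In this section, $\mu$ is any probability measure on $\{0,1\}^{\cE}$ satisfying (\ref{eq:CovBound}). We observe $X$ through Gaussian noise, and show that it can be recovered from the innovations of this observation.

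\subsection{Observations and innovations}

Let $B=(B(e),\,e\in\cE)$ be independent standard Brownian motions, independent of $X$, and define
\begin{equation}
Y_t(e)=t\xi_e+B_t(e),\qquad t\geq0,\quad e\in\cE.
\label{eq:Observation}
\end{equation}
Fix finite sets $\Lambda_n\uparrow\cE$. Let $(\cF^n_t)$ be the filtration generated by the coordinates of $Y$ in $\Lambda_n$, and $(\cF_t)$ the filtration generated by all of them. Writing $Y^n$ for the restriction of $Y$ to $\Lambda_n$, put
\begin{equation}
m^n_t=a^{\Lambda_n}(Y^n_t),\qquad C^n_t=C^{\Lambda_n}(Y^n_t),\qquad W^n_t=Y^n_t-\int_0^tm^n_s\,\dd s.
\label{eq:FiniteInnovation}
\end{equation}
By Theorem~\ref{th:Filtering}, $m^n_t$ and $C^n_t$ are the conditional mean and covariance of $\xi_{\Lambda_n}$ given $\cF^n_t$, the process $W^n$ is an $(\cF^n_t)$-Brownian motion in $\mathbb{R}^{\Lambda_n}$, and
\begin{equation}
\dd m^n_t=C^n_t\,\dd W^n_t.
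\label{eq:Filter}
\end{equation}
Define the progressively measurable process $m_t(e)=\limsup_n m^n_t(e)$. By martingale convergence, for each $t$ and $e$,
\begin{equation}
m^n_t(e)\longrightarrow m_t(e)=\E[\xi_e\,|\,\cF_t]\quad\text{almost surely and in }L^2.
\label{eq:MeanConv}
\end{equation}
The innovation process is
\begin{equation}
W_t(e)=Y_t(e)-\int_0^tm_s(e)\,\dd s,\qquad t\geq0,\quad e\in\cE.
\label{eq:Innovation}
\end{equation}
Its coordinates are independent standard Brownian motions, again by Theorem~\ref{th:Filtering}.

Martingale convergence also shows that each entry of $C^n_t$ converges. This does not suffice for our purposes, since part of the $\ell^2$ norm of a column could escape to infinity. The next theorem shows that it does not.

\begin{theorem}[Convergence of conditional covariances]
\label{th:Columns}
For every $e\in\cE$ and $T>0$,
\begin{equation*}
\lim_{n,n'\to\infty}\int_0^T\E\left[\|(C^{n'}_t-C^n_t)\delta_e\|^2\right]\dd t=0.
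\end{equation*}
\end{theorem}

\begin{proof}
Take $n\leq n'$ with $e\in\Lambda_n$, and let $D_t=m^{n'}_t(e)-m^n_t(e)$, so that $D_0=0$ and $|D_t|\leq1$. We work in the filtration $(\cF^{n'}_t)$. On the coordinates in $\Lambda_n$, (\ref{eq:FiniteInnovation}) gives
\begin{equation*}
\dd W^n_t=\dd W^{n'}_t+(m^{n'}_t-m^n_t)\,\dd t.
\end{equation*}
The stochastic integral in (\ref{eq:Filter}) has a continuous integrand. It is thus a limit of Riemann sums, and is unchanged in the larger filtration. Since the matrices are symmetric, it follows that
\begin{equation}
\dd D_t=\langle (C^{n'}_t-C^n_t)\delta_e,\dd W^{n'}_t\rangle-R_t\,\dd t,\qquad R_t=\langle C^n_t\delta_e,\,m^{n'}_t-m^n_t\rangle.
\label{eq:Difference}
\end{equation}
The vector $C^n_t\delta_e$ is $\cF^n_t$-measurable and supported on $\Lambda_n$. Hence, $R_t$ is the conditional expectation of $\langle C^n_t\delta_e,\xi_{\Lambda_n}-m^n_t\rangle$ given $\cF^{n'}_t$. Using Jensen's inequality, conditioning on $\cF^n_t$, and applying (\ref{eq:CovBound}), we obtain
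\begin{equation*}
\E[R_t^2]\leq\E\left[\langle C^n_t\delta_e,\xi_{\Lambda_n}-m^n_t\rangle^2\right]=\E\left[\langle\delta_e,(C^n_t)^3\delta_e\rangle\right]\leq1.
\end{equation*}
It\^o's formula for $D_t^2$ and (\ref{eq:Difference}) now yield
\begin{equation*}
\int_0^T\E\left[\|(C^{n'}_t-C^n_t)\delta_e\|^2\right]\dd t=\E[D_T^2]+2\int_0^T\E[D_tR_t]\,\dd t\leq\|D_T\|_2^2+2\int_0^T\|D_t\|_2\,\dd t.
\end{equation*}
The right-hand side tends to zero by (\ref{eq:MeanConv}) and dominated convergence.
\end{proof}

\subsection{Recovering the configuration}

\begin{theorem}[Stochastic representation]
\label{th:Representation}
Let $\mu$ satisfy (\ref{eq:CovBound}), and let $\Psi$ be the map $(X,B)\mapsto W$ defined by (\ref{eq:Observation}) and (\ref{eq:Innovation}). There exists a measurable map $\Phi$ such that $(X,B)=\Phi(W)$ almost surely. For every automorphism $\gamma$ preserving $\mu$, both $\Psi$ and $\Phi$ commute with $\gamma$ almost surely.
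\end{theorem}

\begin{proof}
Fix $e\in\cE$ and $T>0$, and consider only indices $n$ with $e\in\Lambda_n$. The bulk of the proof consists in showing that $Y_T(e)$ is almost surely equal to a function of $W$.

We first express $Y_T(e)$ in terms of $W^n$. For a continuous path $w:[0,T]\to\mathbb{R}^{\Lambda_n}$, the equation
\begin{equation*}
y_t=w_t+\int_0^ta^{\Lambda_n}(y_s)\,\dd s
\end{equation*}
has a unique solution, and $F_n(w)=y_T(e)$ is a Lipschitz, continuously differentiable function of $w$. From (\ref{eq:FiniteInnovation}), we have $Y_T(e)=F_n(W^n)$. The derivative $z$ of $y$ in the direction $\int_0^{\cdot}\eta_s\,\dd s$ solves $\dot z_t=\eta_t+C^{\Lambda_n}(y_t)z_t$, with $z_0=0$. Let $v^n$ solve the backward equation
\begin{equation}
v^n_s=\delta_e+\int_s^TC^{\Lambda_n}(y_t)\,v^n_t\,\dd t,\qquad s\in[0,T].
\label{eq:Backward}
\end{equation}
The derivative of $t\mapsto\langle v^n_t,z_t\rangle$ is $\langle v^n_t,\eta_t\rangle$, so the directional derivative of $F_n$ is
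\begin{equation}
z_T(e)=\int_0^T\langle v^n_s,\eta_s\rangle\,\dd s.
\label{eq:Derivative}
\end{equation}
By (\ref{eq:CovBound}) and Gr\"onwall's lemma, $\|v^n_s\|\leq\mathrm{e}^{T}$ for every $w$. Consequently,
\begin{equation}
\left|F_n\left(w+\int_0^{\cdot}\eta_s\,\dd s\right)-F_n(w)\right|\leq\mathrm{e}^T\int_0^T\|\eta_s\|\,\dd s.
\label{eq:Lipschitz}
\end{equation}

Next, we show that the derivatives concentrate on finite sets of edges, uniformly in $n$. From now on, $v^n$ is evaluated at $w=W^n$, so that the matrix in (\ref{eq:Backward}) is $C^n_t$. By Theorem~\ref{th:Columns} and a diagonal argument, we may pass to a subsequence along which, almost surely and for almost every $t\in[0,T]$, the vectors $C^n_t\delta_{e'}$ converge in $\ell^2(\cE)$ for all $e'\in\cE$. The operators $C^n_t$ have norm at most one, so they then converge strongly to an operator $C_t$ of norm at most one. Let $v$ be the solution in $\ell^2(\cE)$ of $v_s=\delta_e+\int_s^TC_tv_t\,\dd t$, given by Picard iteration. It also satisfies $\|v_s\|\leq\mathrm{e}^T$. Gr\"onwall's lemma and dominated convergence give
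\begin{equation*}
\sup_{s\leq T}\|v^n_s-v_s\|\leq\mathrm{e}^T\int_0^T\|(C^n_t-C_t)v_t\|\,\dd t\longrightarrow0\quad\text{almost surely}.
\end{equation*}
Therefore, for every finite $K\subset\cE$,
\begin{equation}
\lim_{n\to\infty}\E\left[\int_0^T\sum_{e'\notin K}v^n_s(e')^2\,\dd s\right]=\E\left[\int_0^T\sum_{e'\notin K}v_s(e')^2\,\dd s\right]=:\varepsilon(K),
\label{eq:Tight}
\end{equation}
and $\varepsilon(K)\to0$ as $K\uparrow\cE$.

We now average out the coordinates outside $K$. For $n$ so large that $K\subset\Lambda_n$, let $F_n^K$ be the function of the paths indexed by $K$ obtained by integrating $F_n$ against Wiener measure in the coordinates $\Lambda_n\backslash K$. A subscript $K$ will denote restriction to $K$. The coordinates of $W^n$ are independent Brownian motions. Applying Theorem~\ref{th:Filtering}(d) conditionally on $W^n_K$, and using (\ref{eq:Derivative}) and (\ref{eq:Tight}), we find
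\begin{equation}
\limsup_{n\to\infty}\left\|Y_T(e)-F^K_n(W^n_K)\right\|_2^2\leq\varepsilon(K).
\label{eq:Poincare}
\end{equation}
The function $F^K_n$ inherits the bound (\ref{eq:Lipschitz}), and $W_K-W^n_K$ is the integral of $(m^n-m)_K$. Hence,
\begin{equation}
\left\|F^K_n(W_K)-F^K_n(W^n_K)\right\|_2\leq\mathrm{e}^T\sum_{e'\in K}\int_0^T\|m^n_s(e')-m_s(e')\|_2\,\dd s,
\label{eq:Replace}
\end{equation}
which tends to zero by (\ref{eq:MeanConv}), because $K$ is finite. From (\ref{eq:Poincare}) and (\ref{eq:Replace}), the $L^2$ distance from $Y_T(e)$ to the closed subspace of functions of $W$ is at most $\varepsilon(K)^{1/2}$. Letting $K\uparrow\cE$, this distance is zero.

Since $e$ and $T$ are arbitrary and the paths are continuous, $Y$ is almost surely a function of $W$. So are $\xi_e=\lim_{t\to\infty}Y_t(e)/t$ and $B_t(e)=Y_t(e)-t\xi_e$. This defines $\Phi$.

Finally, let $\gamma$ preserve $\mu$. The pair $(\gamma X,\gamma B)$ has the law of $(X,B)$, and its observation process is $\gamma Y$. The conditional expectation in (\ref{eq:MeanConv}) makes no reference to the sets $\Lambda_n$. Viewing $m_t$ as a function of $Y$, we thus have $m_t(\gamma Y)=\gamma m_t(Y)$ almost surely for each $t$. By Fubini's theorem and (\ref{eq:Innovation}), $\Psi(\gamma X,\gamma B)=\gamma W$ almost surely. Applying $\Phi$ to both sides gives $\Phi(\gamma W)=\gamma\Phi(W)$.
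\end{proof}

The approximations in the proof are not equivariant, and they need not be. Their role is only to show that the equivariant map $\Psi$ loses no information. For this reason, neither amenability nor unimodularity enters the argument. The following example shows what can go wrong without (\ref{eq:CovBound}).

\begin{ex}
Suppose $\cE$ is infinite, and let $\mu$ give probability $1/2$ to each of the empty and full configurations. Here, $C^\Lambda(0)$ has norm $|\Lambda|/4$. By the law of large numbers, $Y_t$ determines $X$ for every $t>0$. Hence $m_t=\xi$ and $W=B$, which is independent of $X$.
\end{ex}

\section{Wired boundary conditions}
\label{sect:Wired}

Limit measures exist by compactness, but a subsequential limit need not be invariant. We show in this section that wired boundary conditions provide an invariant one on every graph.

For a finite set $U\subset\cV$, let $\cE(U)$ be the set of edges with at least one end in $U$. Let $\cG_U$ be the multigraph with edge set $\cE(U)$ obtained by merging $\cV\backslash U$ into a single vertex. We abbreviate $Z_{\cG_U}$ to $Z_U$, and $U\backslash\{u\}$ to $U-u$. In $\cG_U$, we have
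\begin{equation}
c(\omega)=|\omega|-|U|+k_U(\omega),
\label{eq:Cycles}
\end{equation}
where $k_U(\omega)$ is the number of clusters of $\omega$ in $\cG$ that are contained in $U$.

\subsection{A recursion with nonnegative coefficients}

Assume for now that $0<q\leq1$, and let $p=q\beta/(1+q\beta)$. Define $f(U)=\E[q^{k_U}]$, the expectation being taken under Bernoulli bond percolation of parameter $p$. From (\ref{eq:FiniteMeasure}) and (\ref{eq:Cycles}),
\begin{equation}
f(U)=(1-p)^{|\cE(U)|}q^{|U|}Z_U.
\label{eq:fZ}
\end{equation}
The next proof passes from undirected to directed percolation, a classical device (see \cite{McDiarmid81}). It underlies the cluster-popping method of \cite{GP14} and \cite{GJ19} for connected subgraphs.

\begin{theorem}[Recursion]
\label{th:Recursion}
There exist numbers $\theta_u(S)\geq0$, indexed by the vertices $u$ and the finite sets $S\ni u$, such that, for every finite $U\ni u$,
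\begin{equation}
f(U)=f(U-u)-\sum_{S:\,u\in S\subseteq U}\theta_u(S)\,f(U\backslash S).
\label{eq:Recursion}
\end{equation}
\end{theorem}

\begin{proof}
For a finite set $A$, let $g(A)$ be the expectation of $q$ raised to the number of clusters of percolation on the subgraph induced by $A$, with $g(\varnothing)=1$. If $Q_a$ denotes the cluster of any given $a\in A$ in that subgraph, conditioning on $Q_a$ gives
\begin{equation}
g(A)=q\,\E[g(A\backslash Q_a)].
\label{eq:AnyRoot}
\end{equation}
Let $A_0$ be the set of vertices of $U$ not connected to $\cV\backslash U$. Conditioning on $A_0$, and using $k_U=k_{U-u}+\mathbf{1}_{\{u\in A_0\}}$, we have
\begin{equation}
f(U)=\E[g(A_0)],\qquad f(U-u)-f(U)=\frac{1-q}{q}\,\E\left[g(A_0)\mathbf{1}_{\{u\in A_0\}}\right].
\label{eq:fg}
\end{equation}

Now replace each edge by two opposite arcs, all independently open with probability $p$. We say that a vertex reaches another if an open directed path, possibly empty, leads from the first to the second. The set of vertices reaching a given target set has the same law as the union of the undirected clusters meeting that target. Indeed, a search from the target tests each edge at most once, and in a single direction. We may thus take $A_0$ in (\ref{eq:fg}) to be the set of vertices of $U$ that do not reach $\cV\backslash U$.

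Construct $A_0\supseteq A_1\supseteq\cdots$ as follows. If $A_{i-1}$ is nonempty, choose $u_i\in A_{i-1}$, and obtain $A_i$ by removing from $A_{i-1}$ the vertices that reach $u_i$. The choice of $u_i$ may depend on $A_0,\ldots,A_{i-1}$ and on the arcs that do not have both ends in $A_{i-1}$. No open arc leaves $A_i$. The event that $(A_0,\ldots,A_i)$ takes given values is determined by the arcs that do not have both ends in the last of these sets. Given these arcs and $A_0,\ldots,A_i$, the arcs inside $A_i$ are therefore still independently open with probability $p$. By (\ref{eq:AnyRoot}), the sequence $q^ig(A_i)$, stopped when $A_i$ becomes empty, is a martingale whichever way the vertices $u_i$ are chosen.

Let $S^*$ be the set of vertices reached by $u$, so that $u\in A_0$ if and only if $S^*\subseteq U$. On this event, choose $u_1=u$. For $i\geq2$, let $u_i$ be the first vertex of $A_{i-1}$, in a fixed enumeration of $\cV$, that ends an open path from $u$ whose other vertices lie outside $A_{i-1}$. This rule examines only arcs with tail outside $A_{i-1}$. It finds a vertex if and only if $S^*\cap A_{i-1}\neq\varnothing$. Hence, the first index $r\geq1$ such that $S^*\cap A_r=\varnothing$ is a bounded stopping time, and
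\begin{equation}
\E\left[g(A_0)\mathbf{1}_{\{u\in A_0\}}\right]=\sum_{S:\,u\in S\subseteq U}\E\left[q^rg(A_r)\mathbf{1}_{\{S^*=S\}}\right].
\label{eq:Stopping}
\end{equation}

Fix $S$. The event $\{S^*=S\}$ depends only on the arcs with tail in $S$. On this event, no open arc leaves $S$, all of $u_1,\ldots,u_r$ lie in $S$, and $S\cap A_i$ consists of the vertices of $S$ reaching none of $u_1,\ldots,u_i$. It follows that $r$ is a function of the arcs with tail in $S$, and that this function is the same for every $U\supseteq S$. Moreover, every vertex of $S$ reaches one of $u_1,\ldots,u_r$. Thus $A_r$ is the set of vertices of $U\backslash S$ that do not reach $\cV\backslash(U\backslash S)$. This last set depends only on the arcs with tail in $U\backslash S$. By independence and the first identity in (\ref{eq:fg}), the term indexed by $S$ in (\ref{eq:Stopping}) equals $\E[q^r\mathbf{1}_{\{S^*=S\}}]\,f(U\backslash S)$. The second identity in (\ref{eq:fg}) then gives (\ref{eq:Recursion}), with
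\begin{equation*}
\theta_u(S)=(1-q)\,\E\left[q^{r-1}\mathbf{1}_{\{S^*=S\}}\right].\qedhere
\end{equation*}
\end{proof}

\subsection{The wired measure}

Relation (\ref{eq:Recursion}) has the form of the fundamental identity for a hard-core lattice gas with negative activities. The induction below is the standard one in that setting; see \cite{Shearer85} and \cite{SS05}.

\begin{cor}[Wired measure]
\label{th:Wired}
For all $\beta>0$ and $q\in[0,1]$, the measures $\phi_{\cG_U,\beta,q}$ converge weakly as $U\uparrow\cV$. The limit, denoted by $\phi^{\mathrm{w}}_{\beta,q}$, does not depend on the exhaustion and is invariant under all automorphisms of $\cG$.
\end{cor}

\begin{proof}
Suppose first that $q>0$, and let $\rho_u(U)=f(U-u)/f(U)$. We prove by induction on $|U'|$ that $\rho_u(U)\leq\rho_u(U')$ whenever $u\in U\subseteq U'$. There is nothing to prove if $|U'|=1$. Enumerating each $S$ as $\{u,s_1,\ldots,s_\ell\}$, we rewrite (\ref{eq:Recursion}) as
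\begin{equation*}
\frac{1}{\rho_u(U)}=1-\sum_{S:\,u\in S\subseteq U}\theta_u(S)\prod_{j=1}^{\ell}\rho_{s_j}\left(U\backslash\{u,s_1,\ldots,s_{j-1}\}\right).
\end{equation*}
When $U$ is replaced by $U'$, no product decreases, by the induction hypothesis, and the sum acquires further nonnegative terms. Since both ratios are positive, the claim follows.

By (\ref{eq:fZ}), $Z_{U-u}/Z_U=q(1-p)^{b}\rho_u(U)$, where $b$ is the number of edges from $u$ to $\cV\backslash U$. Hence $Z_{U-u}/Z_U$ is nondecreasing in $U$. This extends to $q=0$, because $Z_U$ is a polynomial in $q$ which is positive at $0$. Furthermore, (\ref{eq:Cycles}) and $k_U\leq k_{U-u}+1$ show that each $\omega\subseteq\cE(U-u)$ has at least as many independent cycles in $\cG_{U-u}$ as in $\cG_U$, so that $Z_{U-u}\leq Z_U$. By telescoping, for every finite $S\subset\cV$, the ratio $Z_{U\backslash S}/Z_U$ increases to a limit in $(0,1]$ as $U\uparrow\cV$.

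Let $D$ be a finite set of edges, $S$ the set of their ends, and $U\supseteq S$. Denote by $Z'_U$ the partition functions of the graph $(\cV,\cE\backslash D)$. No edge of $D$ belongs to $\cE(U\backslash S)$, so $Z'_{U\backslash S}=Z_{U\backslash S}$. Therefore,
\begin{equation*}
\phi_{\cG_U,\beta,q}(\omega\cap D=\varnothing)=\frac{Z'_U}{Z_U}=\frac{Z_{U\backslash S}/Z_U}{Z'_{U\backslash S}/Z'_U}.
\end{equation*}
The numerator and the denominator converge monotonically to positive limits, which cannot depend on the exhaustion. By inclusion--exclusion, all finite-dimensional marginals converge. An automorphism maps exhaustions to exhaustions, whence the invariance.
\end{proof}

\section{Factors of iid and the Bernoulli property}
\label{sect:Main}

We are now in a position to state the main result.

\begin{theorem}[Factor of iid]
\label{th:Main}
Let $\cG$ be a countably infinite, locally finite graph.
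\begin{enumerate}
\item[\rm(a)] Every limit measure $\mu$ that is invariant under a group $\Gamma$ of automorphisms of $\cG$ is a $\Gamma$-factor of iid. Moreover, if $\mathbb{W}$ denotes Wiener measure, then $\mu\otimes\mathbb{W}^{\cE}$ and $\mathbb{W}^{\cE}$ are $\Gamma$-equivariantly isomorphic.
\item[\rm(b)] For all $\beta>0$ and $q\in[0,1]$, these conclusions hold for $\phi^{\mathrm{w}}_{\beta,q}$ with $\Gamma=\mathrm{Aut}(\cG)$. In other words, they hold for the wired random-cluster measure with any $p\in(0,1)$ and $0<q\leq1$, and for the wired arboreal gas with any $\beta>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{th:Covariance}, $\mu$ satisfies (\ref{eq:CovBound}). The pair $(X,B)$ has law $\mu\otimes\mathbb{W}^{\cE}$, and $W$ has law $\mathbb{W}^{\cE}$. The maps $\Psi$ and $\Phi$ of Theorem~\ref{th:Representation} are equivariant and inverse to one another outside null sets. The first component of $\Phi$ is the required factor map. This proves (a), and (b) follows from Corollary~\ref{th:Wired}.
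\end{proof}

\begin{cor}[Mixing and Bernoulli property]
\label{th:Bernoulli}
Let $\cG$ be a Cayley graph of an infinite, finitely generated group $\Gamma$. Every $\Gamma$-invariant limit measure is mixing. If $\Gamma$ is amenable, every such measure is isomorphic to a Bernoulli shift over $\Gamma$.
\end{cor}

\begin{proof}
Give each $\gamma\in\Gamma$ independent Brownian motions $B^{\gamma,s}$, indexed by the elements $s$ of the symmetric generating set. Assign $(B^{\gamma,s}+B^{\gamma s,s^{-1}})/\sqrt2$ to the edge $\{\gamma,\gamma s\}$. This exhibits $\mathbb{W}^{\cE}$ as a factor of a Bernoulli shift over $\Gamma$. By Theorem~\ref{th:Main}, so is the limit measure. Bernoulli shifts over infinite groups are mixing, and mixing passes to factors. Over a countably infinite amenable group, every factor of a Bernoulli shift is isomorphic to a Bernoulli shift \cite{OW87}.
\end{proof}

The following example illustrates that no decay of correlations is hidden in the hypotheses.

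\begin{ex}
Consider any subsequential limit of the arboreal gas on growing $d$-dimensional tori. It is a translation-invariant limit measure on $\mathbb{Z}^d$, and is thus isomorphic to a Bernoulli shift by Corollary~\ref{th:Bernoulli}. This holds for every $\beta$, including any point of phase transition. It applies in particular to the measures studied in \cite{BCH24} for $d\geq3$ and large $\beta$, under which infinite trees exist and the truncated two-point function decays like $|x|^{2-d}$.
\end{ex}

\begin{rem}
Theorem~\ref{th:Main}(a) also applies to the free measure whenever the free finite-volume measures have an invariant subsequential limit. We do not prove that they have one on every graph. Whether or not a limit is invariant, Theorem~\ref{th:Representation} represents it equivariantly with respect to all the automorphisms that preserve it.
\end{rem}

\section{Conclusion}
\label{sect:Conclusion}

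We have shown that invariant limits of the random-cluster model with $q\leq1$ and of the arboreal gas are factors of iid, on every locally finite graph and for all parameters. For the wired measure, this completes the result of \cite{HJL02} to the whole range $q>0$. The role played there by monotonicity is taken here by a single bound on covariance matrices, under which the innovation process determines the configuration.

Two questions remain. First, our factor map is only shown to be measurable, and it would be interesting to decide when it can be replaced by a finitary one, as is done for $q\geq1$ in \cite{HS22}. Second, over a nonamenable group, we obtain a Bernoulli shift only after taking the product with independent Brownian motions. We do not determine whether these can be dispensed with.

\appendix

\section{Gaussian observations}
\label{sect:Appendix}

Parts (a) to (c) below are classical in filtering theory; see \cite{FKK72}. We use the notation of Section~\ref{sect:Representation}.

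\begin{theorem}[Properties of Gaussian observations]
\label{th:Filtering}
For any law $\mu$ on $\{0,1\}^{\cE}$, the following hold.
\begin{enumerate}
\item[\rm(a)] Posterior law: given $\cF^n_t$, the vector $\xi_{\Lambda_n}$ has mean $m^n_t$ and covariance matrix $C^n_t$.
\item[\rm(b)] Innovations: $W^n$ is an $(\cF^n_t)$-Brownian motion in $\mathbb{R}^{\Lambda_n}$, and the coordinates of $W$ are independent standard Brownian motions.
\item[\rm(c)] Filtering equation: $\dd m^n_t=C^n_t\,\dd W^n_t$.
\item[\rm(d)] Poincar\'e inequality: let $F$ be a Lipschitz, continuously differentiable function on $C([0,T];\mathbb{R}^d)$, whose derivative at $w$ in the direction $\int_0^{\cdot}\eta_s\,\dd s$ is $\int_0^T\langle v_s(w),\eta_s\rangle\,\dd s$. Under Wiener measure, $\mathrm{Var}(F)\leq\E[\int_0^T\|v_s\|^2\,\dd s]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Given $\xi_{\Lambda_n}$, the path $Y^n$ on $[0,t]$ has density $\exp(\langle\xi_{\Lambda_n},Y^n_t\rangle-t\|\xi_{\Lambda_n}\|^2/2)$ with respect to Wiener measure. Since $\|\xi_{\Lambda_n}\|^2=|\Lambda_n|/4$ is constant, Bayes' formula gives (a).

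For (b), write $W_t(e)=B_t(e)+\int_0^t(\xi_e-m_s(e))\,\dd s$. The increments of $B$ after time $t$ are independent of $\cF_t$, and $\E[\xi_e-m_s(e)\,|\,\cF_t]=0$ for $s\geq t$. Hence the coordinates of $W$ are continuous $(\cF_t)$-martingales, with the same quadratic covariations as those of $B$. L\'evy's characterization applies to each finite set of coordinates. The argument for $W^n$ is identical.

For (c), apply It\^o's formula to $m^n_t=a^{\Lambda_n}(Y^n_t)$, with $\dd Y^n_t=\dd W^n_t+m^n_t\,\dd t$. The martingale part is $C^n_t\,\dd W^n_t$. The finite-variation part vanishes because $m^n$ is a martingale, by (a).

Part (d) follows from the Clark--Ocone formula (Proposition~1.3.14 of \cite{Nualart06}), It\^o's isometry and Jensen's inequality.
\end{proof}

\end{document}
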